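\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Transportation--cost inequalities in space and time]{Transportation--cost inequalities in space and time for the $\Phi^4_3$ dynamics up to the critical point}
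\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Talagrand's quadratic transportation--cost inequality for the law of the entire trajectory of the dynamical $\Phi^4_3$ model. The time interval is infinite, and the cost dominates both the uniform and the space--time $L^2$ distance. The best constant, taken over all initial conditions, stays bounded as the volume grows if and only if the susceptibility does. Thus the inequality characterizes the high temperature phase. We also show that throughout this phase the dynamics contracts the quadratic Wasserstein distance exponentially fast, uniformly in the volume. The main step is a self-improving gradient estimate on path space, obtained from a local feedback control. It requires no decay of the second moment of the linearized flow.
\end{abstract}

\maketitle

\section*{Introduction}

Let $E$ be a Polish space and let $d$ be a lower semicontinuous distance on $E$ which may take the value $+\infty$. A probability measure $\mu$ on $E$ satisfies \emph{Talagrand's inequality} $T_2(C)$ if
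\begin{align}\label{eqn:T2}
 \W_2(\nu,\mu)^2 := \inf_{\pi \in \Pi(\nu,\mu)} \int_{E\times E} d(x,y)^2\, d\pi(x,y) \leq C\, H(\nu\,|\,\mu)
\end{align}
for every probability measure $\nu$. Here $\Pi(\nu,\mu)$ is the set of couplings and $H$ is the relative entropy. The inequality was discovered for Gaussian measures in \cite{Tal96}, and Gozlan \cite{Goz09} identified it with dimension--free Gaussian concentration. Suppose that $E$ is the space of trajectories of a spatially extended system. Then a constant which is independent of the time horizon and of the volume says that the system concentrates, in space and in time, as well as a family of independent Gaussian variables.

For diffusions, constants independent of the time horizon go back to Djellout, Guillin and Wu \cite{DGW04} and to Wu and Zhang \cite{WZ04}. They assume that the drift is dissipative, so that two solutions driven by the same noise approach each other. Stochastic heat equations with function valued solutions were treated on bounded time intervals in \cite{KS19,SZ19}. Riedel \cite{Rie17} transported the Gaussian inequality through the solution map of a rough differential equation. He obtained the analogue of \eqref{eqn:T2} for every exponent below $2$, and he proposed to pursue the question for the singular SPDEs of \cite{Hai14,GIP15}. This was taken up by Gasteratos and Jacquier \cite{GJ23} and by Bailleul, Hoshino and Takano \cite{BHT25}. Their inequalities apply to large classes of equations and encode tail estimates. They are weaker than \eqref{eqn:T2}, and they are not designed to be uniform in the volume or in time.

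In this article we determine exactly when the uniform inequality holds for the dynamical $\Phi^4_3$ model
\begin{align}\label{eqn:phi4}
 d\varphi_t = \big(\Delta \varphi_t - \lambda \varphi_t^3 + (\infty - r)\varphi_t\big)\, dt + \sqrt{2}\, dW_t, \qquad \varphi_0 = x,
\end{align}
on the torus $\Lambda = (\R/L\Z)^3$. Here $\lambda > 0$, $r \in \R$, and $W$ is a cylindrical Wiener process on $L^2(\Lambda)$. Let $\bP_x$ be the law of $(\varphi_t)_{t \geq 0}$, let $\mu_L$ be the invariant measure, and let
\begin{align*}
 \chi_L = L^{-3} \int \langle \varphi, 1\rangle^2\, d\mu_L(\varphi)
\end{align*}
be the \emph{susceptibility}. The \emph{high temperature phase} is the set of parameters for which $\sup_L \chi_L < \infty$. It contains all $r$ above a finite critical value $r_c(\lambda)$ and no $r$ below it (cf. \cite[Section 1]{BD24} and \cite{FSS76,CGW22}). We compare trajectories by means of
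\begin{align}\label{eqn:metric}
 d(\varphi,\psi)^2 = \sum_{k = 0}^\infty\ \sup_{k \leq t < k+1} \| \varphi_t - \psi_t \|_{L^2}^2 .
\end{align}
Our main result, Theorem \ref{thm:main}, concerns the smallest constant $C_L$ for which all the laws $\bP_x$ satisfy $T_2(C_L)$. It states that $C_L \geq 2\chi_L$, and that $C_L$ is bounded above in terms of $\lambda$, $r$ and $\chi_L$ alone. In particular,
\begin{align*}
 \sup_L C_L < \infty \qquad \Longleftrightarrow \qquad \sup_L \chi_L < \infty .
\end{align*}
The inequality passes to the stationary process and to infinite volume (Corollary \ref{cor:limits}). In the same phase, $\bP_x$ and $\bP_y$ can be coupled in such a way that
\begin{align}\label{eqn:contraction_intro}
 \E \sup_{t \geq 0}\, e^{2\eta t} \|\varphi_t - \psi_t\|_{L^2}^2 \leq C \|x - y\|_{L^2}^2,
\end{align}
with $C$ and $\eta > 0$ independent of $L$, $x$ and $y$ (Theorem \ref{thm:contraction}).

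The closest earlier results are of two kinds. Bauerschmidt and Dagallier \cite{BD24} proved the logarithmic Sobolev inequality for the \emph{static} measure in the whole high temperature phase. In two dimensions, Bauerschmidt, Dagallier and Weber \cite{BDW25} deduced from it that the infinite volume dynamics is ergodic. These results concern the law at a single time. On the other hand, Kunick and Tsatsoulis \cite{KT22} (for $\Phi^4_2$ at large mass) and Duch, Hairer, Yi and Zhao \cite{DHYZ25} (for $\Phi^4_3$ at small coupling) showed that moments of the linearized flow $J_t$ decay exponentially. Such decay is a substitute for dissipativity, but it is known only in these perturbative regimes. Nor is it a consequence of fast mixing. For a one-dimensional diffusion in a double well potential with small noise, $\E J_t^2$ grows exponentially, because of the trajectories which linger near the local maximum (see \cite{Mon26} for the finite dimensional theory). So we need a coupling other than the synchronous one.

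We now describe the proof. Section \ref{sec:criterion} reduces \eqref{eqn:T2} to a gradient estimate for functionals of the path. Section \ref{sec:model} provides two inputs, both obtained by adapting known methods. The first is that moments of $J_t$ grow at most like $e^{Kt}$ and propagate at finite speed, for all $\lambda$ and $r$. The second is that the solutions started from $+\infty$ and $-\infty$ approach each other at some small rate $c$. The new step is in Section \ref{sec:main}, where we combine these inputs although $K$ may be much larger than $c$. We wait until a large time $n$. Then, in a box of side comparable to $n$, we push the solution towards the minimal one by a linear feedback whose strength is also comparable to $n$. This destroys the derivative with respect to the initial condition, however large it has become. The control is nevertheless exponentially cheap, since its size is governed by the \emph{distance} between solutions and not by the derivative. The error caused by the control is a small and localized change of measure, which we estimate by the very gradient bound we are proving. Its best constant $a$ therefore satisfies $a \leq C + a/2$. Feedback of this type is familiar from asymptotic couplings \cite{Hai02}, and the use of extremal solutions follows the theory of attractive spin systems \cite{Hol85,MO94}. Section \ref{sec:tails} records consequences for tail estimates, and the appendix contains the analysis of the linearized equation.

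The argument of Section \ref{sec:main} uses little about \eqref{eqn:phi4} apart from monotonicity and the two inputs. We expect it to apply to other ferromagnetic dynamics. We make no claim about the optimal dependence of $C_L$ on $\chi_L$.

\subsection*{Notation}

We write $\langle \cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and the norm of $L^2$, with $\|h\| = \infty$ if the distribution $h$ is not in $L^2$. For $L \in \N$, the torus is the union of the unit cubes $Q_j = j + [0,1)^3$, $j \in (\Z/L\Z)^3$. We set $\|h\|_j = \|\one_{Q_j} h\|$, and $|j|$ is the distance from $j$ to $0$ in the maximum norm. The symbol $\|\cdot\|_{L^p}$ always refers to the underlying probability space, and $(\F_t)$ is the usual augmentation of the filtration of $W$. We fix $\kappa = 1/100$. Unless stated otherwise, constants may depend on $\lambda$, $r$, moment exponents and an upper bound $\bar\chi$ for $\chi_L$. They never depend on $L$ or on the initial condition.

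\section{Transportation inequality on a path space}\label{sec:criterion}

In this section $\cS$ is a separable Banach space continuously embedded in the distributions on $\Lambda$ or on $\R^3$, and $E = C([0,\infty),\cS)$. Besides \eqref{eqn:metric} we use the distance $d_\eta(\varphi,\psi) = \sup_t e^{\eta t}\|\varphi_t - \psi_t\|$.

A \emph{projection} is a map of the form
\begin{align*}
 \pr \colon E \to (\R^N)^n, \qquad \pr \varphi = \big(\langle \varphi_{t_l}, e_1\rangle, \ldots, \langle \varphi_{t_l}, e_N\rangle \big)_{l = 1,\ldots,n},
\end{align*}
where $0 \leq t_1 < \ldots < t_n$ and $e_1,\ldots,e_N$ are orthonormal test functions. For $z \in (\R^N)^n$ put $[z]_k = \max\{|z_l| : k \leq t_l < k+1\}$, with $\max \emptyset = 0$. To $d$ and $d_\eta$ correspond the norms
\begin{align*}
 |z|_d = \Big(\sum_k [z]_k^2\Big)^{1/2} \qquad \text{and} \qquad |z|_{d_\eta} = \max_l e^{\eta t_l}|z_l|.
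\end{align*}
A function $F = f \circ \pr$ is called \emph{cylindrical} if $f$ is smooth and bounded with bounded derivatives. Its $L^2$ gradient with respect to $\varphi_t$ is denoted by $\nabla_t F$; it vanishes unless $t$ is one of the $t_l$. We write $DF[\rho] = \sum_t \langle \nabla_t F, \rho_t\rangle$.

Recall from \cite{BG99} that a measure $\mu$ on a finite dimensional normed space satisfies $T_2(C)$ if and only if, for all bounded Lipschitz functions $f$,
\begin{align}\label{eqn:dual}
 \int \exp\Big( \inf_y \big\{ f(y) + C^{-1}|z - y|^2 \big\}\Big)\, d\mu(z) \leq \exp \int f\, d\mu .
\end{align}

\begin{lemma}\label{lemma:proj}
For either of the two distances and all probability measures $\nu,\mu$ on $E$,
\begin{align*}
 \W_2(\nu,\mu) = \sup_{\pr} \W_2(\nu \circ \pr^{-1}, \mu \circ \pr^{-1}).
\end{align*}
A measure satisfies $T_2(C)$ if and only if all its projections do.
\end{lemma}

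\begin{proof}
Projections are $1$-Lipschitz, which gives one inequality. For the other, choose an orthonormal sequence of test functions whose span is dense in the space of test functions. Let $\pr_n$ use its first $n$ members and the times in $2^{-n}\Z \cap [0,n]$. The bounded continuous costs $n \wedge |\pr_n \varphi - \pr_n \psi|^2$ increase to the squared distance. Every coupling of the projected measures lifts to a coupling of $\nu$ and $\mu$ by disintegration. Optimal costs converge along increasing sequences of bounded continuous cost functions \cite[Lemma 1.1]{Rie17}, so the identity follows. The last statement holds because entropy decreases under projections, and because $T_2(C)$ is preserved by $1$-Lipschitz maps \cite[Lemma 2.1]{DGW04}.
\end{proof}

The following criterion combines martingale representation, as in \cite{CHL97}, with the Hamilton--Jacobi method of \cite{BGL01}.

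\begin{theorem}\label{thm:criterion}
Let $\varphi$ be an adapted process with paths in $E$, and let $A,\eta > 0$. Assume that for every cylindrical $F$ the integrand in $F(\varphi) = \E F(\varphi) + \sqrt2 \int_0^\infty \langle G_s, dW_s\rangle$ satisfies
\begin{align}\label{eqn:gradient}
 \|G_s\|^2 \leq A\, \E\Big[ \Big( \sum_{t \geq s} e^{-\eta(t-s)} \|\nabla_t F(\varphi)\| \Big)^2 \,\Big|\, \F_s \Big].
\end{align}
Then the law of $\varphi$ satisfies $T_2(4Ae^{2\eta}S^2)$ for the distance $d$, where $S = \sum_{k \in \Z} e^{-\eta|k|}$.
\end{theorem}

\begin{proof}
Fix a projection and an integer $T > t_n$. For $m = 0,\ldots,T-1$ consider the following norm and its dual:
\begin{align*}
 |z|_{m}^2 = \sum_k e^{\eta|k-m|}[z]_k^2, \qquad |q|_{m,*}^2 = \sum_k e^{-\eta|k-m|} \Big( \sum_{k \leq t_l < k+1} |q_l| \Big)^2.
\end{align*}
Put $B = Ae^{2\eta}S$. By the Cauchy--Schwarz inequality, \eqref{eqn:gradient} implies for $F = f\circ \pr$ that
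\begin{align}\label{eqn:gradient_m}
 \|G_s\|^2 \leq B\, \E\big[\, |\nabla f(\pr\varphi)|_{m,*}^2 \,\big|\, \F_s\big], \qquad m \leq s < m+1.
\end{align}
Let $f_0$ be bounded and Lipschitz, and define recursively
\begin{align*}
 f_s(z) = \inf_y \Big\{ f_m(y) + \frac{|z-y|_m^2}{4B(s-m)} \Big\}, \qquad m < s \leq m+1.
\end{align*}
By the Hopf--Lax formula, this function is bounded and Lipschitz in $(s,z)$, and
\begin{align}\label{eqn:HJ}
 \partial_s f_s + B |\nabla f_s|_{m,*}^2 \leq 0 \qquad \text{almost everywhere in } (m,m+1) \times (\R^N)^n.
\end{align}
Set $M_s = \E[f_s(\pr \varphi)\,|\,\F_s]$. We claim that $\E e^{M_{m+1}} \leq \E e^{M_m}$. By convexity, \eqref{eqn:HJ} is preserved under mollification in $(s,z)$ on compact subintervals of $(m,m+1)$. We may therefore assume that $f_s$ is smooth with bounded derivatives. The stochastic Fubini theorem gives
\begin{align*}
 dM_s = \E[\partial_s f_s(\pr\varphi)\,|\,\F_s]\, ds + \sqrt2\, \langle G_s, dW_s\rangle,
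\end{align*}
where $G_s$ is the integrand at time $s$ of $f_s \circ \pr$. By \eqref{eqn:gradient_m}, \eqref{eqn:HJ} and It\^o's formula, $e^{M}$ is a supermartingale. This proves the claim, and hence
\begin{align*}
 \E \exp f_T(\pr \varphi) \leq \exp \E f_0(\pr\varphi).
\end{align*}
Finally, $|\sum_m z^{(m)}|_d^2 \leq S \sum_m |z^{(m)}|_m^2$ for arbitrary vectors $z^{(m)}$, again by Cauchy--Schwarz. Thus $f_T(z) \geq \inf_y \{f_0(y) + |z-y|_d^2/(4BS)\}$. We conclude with \eqref{eqn:dual} and Lemma \ref{lemma:proj}.
\end{proof}

\section{The dynamical $\Phi^4_3$ model}\label{sec:model}

\subsection{Solutions and invariant measure}

From now on $\cS$ is the closure of the smooth functions in the H\"older--Besov space $C^{-1/2-\kappa}(\Lambda)$. Let $\xi_\varepsilon$ be the white noise $\partial_t W$ mollified in space at scale $\varepsilon$. The solution of \eqref{eqn:phi4} with an additional \emph{forcing} $u$ is the limit as $\varepsilon \to 0$ of the solutions of
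\begin{align}\label{eqn:mollified}
 \partial_t \varphi = \Delta\varphi - \lambda\varphi^3 + \big(3\lambda c^{(1)}_\varepsilon - 9\lambda^2 c^{(2)}_\varepsilon - r'\big)\varphi + \sqrt2\, \xi_\varepsilon + u,
\end{align}
where $c^{(1)}_\varepsilon \asymp \varepsilon^{-1}$ and $c^{(2)}_\varepsilon \asymp |\log \varepsilon|$ are the usual counterterms. We normalize $r$ as in \cite{BD24}, with reference mass $1$. Then $r' - r$ is bounded uniformly in $L$, and nothing else about $r'$ will be used.

We take the following solution theory as known. Existence and convergence are due to \cite{Hai14,CC18,MW17}; see \cite{HM18b} for differentiability and for shifts of the noise. All of (i)--(iii) can be read off from the formulation of Jagannath and Perkowski \cite{JP23}. Their substitution turns \eqref{eqn:phi4} into a semilinear parabolic equation with coefficients in $C^{-1/2-\kappa}$, which is solved by contraction and in which $u$ and $\alpha$ below enter as bounded coefficients. The order relations are inherited from the maximum principle for \eqref{eqn:mollified}.

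\begin{theorem}\label{thm:solutions}
The following holds almost surely, and likewise for any other starting time.
\begin{itemize}
 \item[(i)] For $x \in \cS$ and bounded measurable $u$ there is a global solution in $C([0,\infty),\cS)$. It is the limit in probability of the solutions of \eqref{eqn:mollified} and has the flow property. At positive times, any two solutions differ by a continuous function. For $u = 0$ it is a Markov process, denoted by $\varphi^x$, with transition kernels $P_t(x,\cdot)$.
 \item[(ii)] The solution is continuously differentiable in $(x,u)$, with derivative $J_{t,0}h + \int_0^t J_{t,s}k_s\, ds$ in the direction $(h,k)$. The operators $J_{t,s}$ are the limits of the solution operators of the linearization of \eqref{eqn:mollified}. They form a cocycle and preserve positivity and boundedness. In particular, the solution is nondecreasing in $x$ and in $u$.
 \item[(iii)] Let $\psi$ be an unforced solution such that $x - \psi_0$ is bounded and nonnegative, and let $\alpha \geq 0$ be bounded and measurable. The equation with the feedback $u = -\alpha(\varphi - \psi)$ has a unique global solution, and $\varphi \geq \psi$. It is continuously differentiable in $x$ along bounded directions $h$. The derivative solves $\rho_t = J_{t,0}h - \int_0^t J_{t,s}(\alpha_s\rho_s)\, ds$ and satisfies $|\rho_t| \leq J_{t,0}|h|$.
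\end{itemize}
Moreover, let $u$ be adapted and almost surely bounded, with $\int \|u_s\|^2\, ds$ bounded by a constant. Then the solution with forcing $u$ is the unforced solution driven by $W + 2^{-1/2}\int_0^\cdot u_s\, ds$. The latter is a Wiener process under the measure with density
\begin{align}\label{eqn:girsanov}
 \exp\Big( - \frac1{\sqrt2} \int \langle u_s, dW_s\rangle - \frac14 \int \|u_s\|^2\, ds \Big).
\end{align}
\end{theorem}

The susceptibility enters only through the next result.

\begin{theorem}[Bauerschmidt--Dagallier]\label{thm:BD}
For every $\bar\chi < \infty$ there is $\gamma = \gamma(\lambda,r,\bar\chi) > 0$ such that $\chi_L \leq \bar\chi$ implies
\begin{align*}
 H(\nu P_t\,|\,\mu_L) \leq e^{-2\gamma t} H(\nu\,|\,\mu_L), \qquad \int e^{\theta\langle \varphi,1\rangle}\, d\mu_L(\varphi) \leq e^{\theta^2L^3/(2\gamma)}
\end{align*}
for all $\nu$, all $t \geq 0$ and all $\theta \in \R$.
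\end{theorem}

\begin{proof}
By \cite[Theorem 1.1]{BD24}, the lattice approximations of $\mu_L$ with susceptibility at most $\bar\chi + 1$ satisfy a logarithmic Sobolev inequality with a constant $\gamma(\lambda,r,\bar\chi)$. This gives both bounds on the lattice. For fixed $L$, the lattice measures converge to $\mu_L$ together with their susceptibilities, $\chi_L$ is finite, and the stationary lattice dynamics converge in law to the stationary solution of \eqref{eqn:phi4} (see \cite{HM18a,ZZ18,GH21} and \cite[Section 6.4]{CGW22}). So the second bound passes to the limit. By lower semicontinuity of the entropy, so does the first when $d\nu/d\mu_L$ is a positive, bounded and continuous function of finitely many Fourier modes. A general density of finite entropy can be approximated by such functions in $L^1(\mu_L)$ with converging entropies, and we use lower semicontinuity once more.
\end{proof}

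\subsection{The linearized flow}

The next proposition holds for all $\lambda > 0$ and $r \in \R$, with constants independent of $\bar\chi$. It is proved in the appendix.

\begin{proposition}\label{prop:jacobian}
For every $p \in [2,\infty)$ there are $C < \infty$ and $K \in \N$ such that for all $x,y \in \cS$, $t > 0$, all $j$ and all bounded $h$,
\begin{align}
 \Big\| \sup_{Q_j} |\varphi^x_t - \varphi^y_t| \Big\|_{L^p} &\leq C (t \wedge 1)^{-1/2}, \label{eqn:coming_down} \\
 \Big\| \sup_{s \leq t} \|J_{s,0}h\|_j \Big\|_{L^p} &\leq Ce^{Kt} \sum_i e^{-|i-j|}\|h\|_i, \label{eqn:jacobian}
\end{align}
where $J$ is the linearization along $\varphi^x$.
\end{proposition}

We fix $K$ for $p = 4$. Since \eqref{eqn:jacobian} is uniform in $x$, it also holds for $J_{\cdot,s}$ conditionally on $\F_s$, with $\F_s$-measurable $h$. By Young's inequality it implies $\E \sup_{s \leq t}\|J_{s,0}h\|^2 \leq Ce^{2Kt}\|h\|^2$.

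\begin{lemma}\label{lemma:ibp}
Let $\varphi = \varphi^x$, let $F$ be cylindrical, and let $k$ be adapted with $\E\int\|k_s\|^2\, ds < \infty$. Then
\begin{align}\label{eqn:ibp}
 \E\Big[F(\varphi)\int_0^\infty \langle k_s, dW_s\rangle\Big] = \sqrt2\ \E\, DF(\varphi)\Big[\int_0^\cdot J_{\cdot,s}k_s\, ds\Big].
\end{align}
Consequently $F(\varphi) = \E F(\varphi) + \sqrt2\int_0^\infty\langle G_s,dW_s\rangle$, where
\begin{align}\label{eqn:G}
 \langle G_s, h\rangle = \E\Big[ \sum_{t \geq s} \langle \nabla_t F(\varphi), J_{t,s}h\rangle \,\Big|\, \F_s\Big].
\end{align}
\end{lemma}

\begin{proof}
Assume first that $k$ is bounded and vanishes for large times. Let $\varphi^\theta$ be the solution with forcing $\theta k$, and let $\cZ^\theta$ be the corresponding density \eqref{eqn:girsanov}. Then $\E[F(\varphi^\theta)\cZ^\theta]$ does not depend on $\theta$. By \eqref{eqn:jacobian} under $\cZ^\theta\PP$ and H\"older's inequality, the $\theta$-derivative of $F(\varphi^\theta)\cZ^\theta$ is bounded in $L^2$ for $|\theta| \leq 1$. We may thus differentiate at $\theta = 0$, which gives \eqref{eqn:ibp}. Both sides are continuous in $k$, so \eqref{eqn:ibp} holds in general. It identifies the integrand in the martingale representation.
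\end{proof}

\begin{remark}\label{rem:ibp}
The proof applies to any bounded functional of solutions whose derivative along the perturbation is controlled by \eqref{eqn:jacobian}. We will need this for two further functionals in Section \ref{sec:main}.
\end{remark}

\subsection{Extremal solutions}

The solutions started from the constants $l \in \N$ increase with $l$. By \eqref{eqn:coming_down} they converge in $\cS$ at every positive time. We call the limit $\varphi^+$, and we define $\varphi^-$ in the same way from the constants $-l$. By continuity of the flow, $\varphi^\pm$ solve the equation at positive times, and $\varphi^-_t \leq \varphi^x_t \leq \varphi^+_t$ for all $x \in \cS$. The bound \eqref{eqn:coming_down} holds for $\varphi^+ - \varphi^-$ by monotone convergence. The laws of $\varphi^+$ and $-\varphi^-$ agree and are translation invariant.

The following proposition is proved by the entropy argument of Holley and Stroock \cite{Hol85,HS87}. That argument was carried out for $\Phi^4_2$ in \cite{BDW25}, and its use in three dimensions is suggested in \cite{DHYZ25}.

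\begin{proposition}\label{prop:sync}
Assume $\chi_L \leq \bar\chi$. There are $C < \infty$ and $c \in (0,1]$ such that
\begin{align*}
 \E\|\varphi^+_t - \varphi^-_t\|_j^2 \leq Ce^{-ct} \qquad \text{for all } j \text{ and all } t \geq 1.
\end{align*}
Moreover, $P_t(x,\cdot) \to \mu_L$ in total variation for every $x \in \cS$.
\end{proposition}

\begin{proof}
Let $h = y - x$ be bounded. By the chain rule, the process $t \mapsto \varphi_t^{x + th}$, $0 \leq t \leq 1$, solves the equation started from $x$ with forcing $u_t = J_{t,0}h$, the linearization being taken along $\varphi^{x+th}$. At time $1$ it equals $\varphi^y_1$. Switch $u$ off when $\int\|u_t\|^2\, dt$ reaches a given level, use \eqref{eqn:girsanov}, and let the level tend to infinity. Lower semicontinuity of the entropy and \eqref{eqn:jacobian} give
\begin{align*}
 H\big(P_1(y,\cdot)\,|\,P_1(x,\cdot)\big) \leq \frac14\, \E\int_0^1\|u_t\|^2\, dt \leq C\|x-y\|^2.
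\end{align*}
Let $\psi$ be a stationary solution driven by $W$, and let $\nu_t$ be the law of $\varphi^+_t$. Joint convexity of the entropy and \eqref{eqn:coming_down} yield $H(\nu_2\,|\,\mu_L) \leq C\,\E\|\varphi^+_1 - \psi_1\|^2 \leq CL^3$. By Theorem \ref{thm:BD}, $H(\nu_t\,|\,\mu_L) \leq CL^3e^{-2\gamma t}$ for $t \geq 2$. The same holds with $\varphi^x$ in place of $\varphi^+$, which proves the last assertion.

The entropy inequality gives $\theta\, \E\langle\varphi^+_t,1\rangle \leq H(\nu_t\,|\,\mu_L) + \theta^2L^3/(2\gamma)$. Choosing $\theta = e^{-\gamma t}$ we obtain $\E\langle \varphi^+_t,1\rangle \leq CL^3e^{-\gamma t}$. By symmetry and translation invariance, the nonnegative function $\delta_t = \varphi^+_t - \varphi^-_t$ satisfies $\E\int_{Q_j}\delta_t \leq Ce^{-\gamma t}$. Hence, by \eqref{eqn:coming_down},
\begin{align*}
 \E\|\delta_t\|_j^2 \leq \Big(\E\int_{Q_j}\delta_t\Big)^{1/2}\Big(\E\int_{Q_j}\delta_t^3\Big)^{1/2} \leq Ce^{-\gamma t/2}.
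\end{align*}
For $1 \leq t \leq 2$ the claim follows directly from \eqref{eqn:coming_down}.
\end{proof}

\section{Applications to the high temperature phase}\label{sec:main}

\subsection{A gradient estimate}

Assume $\chi_L \leq \bar\chi$, and set $\eta = c/(200K)$ with $c$ from Proposition \ref{prop:sync}. For cylindrical $F$ we define the size of the gradient as seen from the time $s$ and the cube $Q_i$ by
\begin{align*}
 |\nabla F|_{s,i} = \sum_{t \geq s}\sum_j e^{-\eta(t - s + |j-i|)}\|\nabla_tF\|_j.
\end{align*}
The following estimate is the core of the paper.

\begin{proposition}\label{prop:key}
There is $a = a(\lambda,r,\bar\chi) < \infty$ such that
\begin{align}\label{eqn:key}
 \big|\E\, DF(\varphi^x)[J_{\cdot,0}h]\big| \leq a\,\|h\|\,\big(\E\,|\nabla F(\varphi^x)|_{0,i}^2\big)^{1/2}
\end{align}
for all $x \in \cS$, all cylindrical $F$, all $i$ and all bounded $h$ supported in $Q_i$.
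\end{proposition}

\begin{proof}
Fix $T < \infty$. Let $a$ be the best constant in \eqref{eqn:key} for functions $F$ which depend only on times in $[0,T]$. It is finite by \eqref{eqn:jacobian}, because
\begin{align}\label{eqn:pairing}
 |DF[\rho]| \leq |\nabla F|_{0,0}\ \sup_{t \leq T}\max_j\, e^{\eta(t + |j|)}\|\rho_t\|_j.
\end{align}
We will show that $a \leq C + a/2$ with $C$ independent of $T$. By translation invariance we may take $i = 0$, and we normalize $\|h\| = 1$. Write
\begin{align*}
 \varphi = \varphi^x, \qquad \rho_t = J_{t,0}h, \qquad \Gamma = \big(\E|\nabla F(\varphi)|_{0,0}^2\big)^{1/2}.
\end{align*}

\emph{Step 1: use of the Markov property.} Freeze the path before time $s$ and apply the definition of $a$ to the solution started from $\varphi_s$. The integrand \eqref{eqn:G} then satisfies
\begin{align}\label{eqn:G_local}
 \|G_s\|_j \leq a\,\E\big[|\nabla F(\varphi)|_{s,j}^2\,\big|\,\F_s\big]^{1/2}.
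\end{align}
Since $|\nabla F|_{s,j} \leq e^{\eta(s + |j|)}|\nabla F|_{0,0}$, every $\F_s$-measurable $k$ satisfies
\begin{align}\label{eqn:bootstrap}
 |\E\langle G_s,k\rangle| \leq a\,\Gamma\, e^{\eta s}\,\nn{k}, \qquad \text{where } \nn{k} := \sum_j e^{\eta|j|}\big(\E\|k\|_j^2\big)^{1/2}.
\end{align}

\emph{Step 2: the controlled process.} Let $n \geq 2$ be an integer, to be chosen at the end. In the rest of the proof, constants do not depend on $n$ or $T$. Put
\begin{align*}
 m = 4Kn, \qquad B = \bigcup_{|j| \leq m}Q_j, \qquad \omega = e^{-cn/4}.
\end{align*}
Let $\varphi^\pm$ now denote the extremal solutions \emph{started at time $1$}. They depend only on the increments of $W$ after time $1$, and $\varphi^-_t \leq \varphi_t \leq \varphi^+_t$ for $t > 1$. Define
\begin{align*}
 A_t = m^2\int_n^t\|\one_B(\varphi^+_s - \varphi^-_s)\|^2\, ds, \qquad \vartheta = \inf\{t \geq n : A_t \geq \omega^2\} \wedge (n+1), \qquad \zeta = \zeta_0(A_{n+1}/\omega^2).
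\end{align*}
Here $\zeta_0 \colon [0,\infty) \to [0,1]$ is a fixed smooth function, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Note that $\vartheta = n+1$ whenever $\zeta > 0$. Proposition \ref{prop:sync} gives $\E A_{n+1} \leq Cm^5e^{-cn}$, so
\begin{align}\label{eqn:zeta_small}
 \PP(\zeta \neq 1) \leq Cm^5\omega^2.
\end{align}

Let $\hat\varphi$ agree with $\varphi$ up to time $n$ and afterwards solve the equation with the feedback
\begin{align*}
 u_t = -m\,\one_{[n,\vartheta]}(t)\,\one_B\,(\hat\varphi_t - \varphi^-_t).
\end{align*}
By Theorem \ref{thm:solutions}(iii) we have $\hat\varphi \geq \varphi^-$. Hence $u \leq 0$ and $\hat\varphi \leq \varphi \leq \varphi^+$. It follows that
\begin{align}\label{eqn:control_small}
 \int\|u_t\|^2\, dt \leq A_\vartheta \leq \omega^2 \leq 1.
\end{align}
Let $\cZ_t$ be the density \eqref{eqn:girsanov} with the integrals taken over $[0,t]$. Put $\cZ = \cZ_{n+1}$ and $\Q = \cZ\,\PP$. By \eqref{eqn:control_small}, $\E[\sup_t\cZ_t^q\,|\,\F_1] \leq C_q$ for every real $q$.

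Under $\Q$, the process $\hat\varphi$ is the unforced solution from $x$ driven by the $(\F_t)$-Wiener process $\hat W = W + 2^{-1/2}\int_0^\cdot u_s\, ds$. Denote its linearization by $\hat J$ and the integrand of $F(\hat\varphi)$ by $\hat G$. Then \eqref{eqn:jacobian} and \eqref{eqn:bootstrap} hold for them under $\Q$, with the same $\Gamma$. We write $\nn{\cdot}_\Q$ for the corresponding norm.

Let $\hat\rho$ be the derivative of $\hat\varphi$ with respect to $x$ in the direction $h$. Since $\varphi^-$ and $\vartheta$ do not depend on $x$, it is given by Theorem \ref{thm:solutions}(iii). In particular $|\hat\rho_t| \leq \hat J_{t,0}|h|$.

\emph{Step 3: a decomposition.} Following Bismut \cite{Bis84}, set
\begin{align*}
 M_t = \frac{1}{\sqrt2}\int_0^{t \wedge 1}\langle\rho_s,dW_s\rangle, \qquad M = M_1.
\end{align*}
Then $\|M\|_{L^4} \leq C$. Since $J_{t,s}\rho_s = \rho_t$, Lemma \ref{lemma:ibp} gives $\E[F(\varphi)M] = \E\, DF(\varphi)[(t \wedge 1)\rho_t]$.

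The variable $\zeta F(\hat\varphi)$ is a function of $(\varphi_t)_{t \leq 1}$ and of the increments of $W$ after time $1$. A forcing supported in $[0,1]$ changes none of $\zeta$, $\vartheta$ and $\varphi^-$. The derivative of $\hat\varphi_t$ along such a forcing $k$ is bounded by $\int_0^{t \wedge 1}\hat J_{t,s}|k_s|\, ds$, which is controlled by \eqref{eqn:jacobian} and the moments of $\cZ$. So Remark \ref{rem:ibp} applies and gives $\E[\zeta F(\hat\varphi)M] = \E\big[\zeta\, DF(\hat\varphi)[(t \wedge 1)\hat\rho_t]\big]$. Therefore
\begin{align*}
 \E\, DF(\varphi)[\rho] &= \E\, DF(\varphi)[(1-t)_+\rho_t] + \E\big[\zeta\, DF(\hat\varphi)[(t \wedge 1)\hat\rho_t]\big] + \E\big[(F(\varphi) - \zeta F(\hat\varphi))M\big] \\
 &=: I_1 + I_2 + I_3.
\end{align*}
By \eqref{eqn:pairing} and \eqref{eqn:jacobian}, $|I_1| \leq C\Gamma$.

\emph{Step 4: the feedback destroys the derivative.} We write $I_2$ as an expectation under $\Q$ with the weight $\zeta/\cZ$. By \eqref{eqn:pairing}, \eqref{eqn:jacobian} and H\"older's inequality, the times $t < n+1$ contribute at most $Ce^{(K+1)n}\Gamma$. For $t \geq n+1$ we have $\hat\rho_t = \hat J_{t,n+1}\hat\rho_{n+1}$, and the weight is $\F_{n+1}$-measurable. So these times contribute
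\begin{align*}
 \E_\Q\big\langle\hat G_{n+1},\,\zeta\cZ^{-1}\hat\rho_{n+1}\big\rangle.
\end{align*}
On $\{\zeta > 0\}$ the damping term $-m\one_B\hat\rho = -m\hat\rho + m\one_{B^c}\hat\rho$ acts during all of $[n,n+1]$. Variation of constants gives on this event
\begin{align*}
 \hat\rho_{n+1} = e^{-m}\hat J_{n+1,0}h + m\int_n^{n+1}e^{-m(n+1-s)}\,\hat J_{n+1,s}(\one_{B^c}\hat\rho_s)\, ds.
\end{align*}
We apply \eqref{eqn:jacobian} in $L^4(\Q)$ to the first term. To the second we apply it twice, first conditionally on $\F_s$ and then to $|\hat\rho_s| \leq \hat J_{s,0}|h|$. As $\eta \leq 1/4$, this yields
\begin{align*}
 \nn{\zeta\cZ^{-1}\hat\rho_{n+1}}_\Q \leq Ce^{Kn}\Big(e^{-m} + \sum_{|i| > m}e^{-(1-\eta)|i|}\Big) \leq Ce^{Kn - m/2} = Ce^{-Kn}.
\end{align*}
With \eqref{eqn:bootstrap} we conclude that
\begin{align}\label{eqn:I2}
 |I_2| \leq Ce^{(K+1)n}\,\Gamma + Ce^{-n/2}\, a\,\Gamma.
\end{align}

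\emph{Step 5: the change of measure is small and localized.} Since $\hat W = W$ on $[0,1]$, the pair $(\hat\varphi,M)$ has the same law under $\Q$ as $(\varphi,M)$ under $\PP$. Hence
\begin{align*}
 I_3 = \E_\Q[F(\hat\varphi)N], \qquad N = M(1 - \zeta/\cZ).
\end{align*}
As $\zeta$ is independent of $\F_1$, we can write $\zeta_t := \E[\zeta\,|\,\F_t] = \E\zeta + \int_0^t\langle g_s,dW_s\rangle$ with $g = 0$ on $[0,1]$. Bayes' formula gives $\E_\Q[N\,|\,\F_t] = M_t(1 - \zeta_t/\cZ_t)$. By It\^o's formula, $N = \int_0^{n+1}\langle k_s,d\hat W_s\rangle$ with
\begin{align*}
 k_s = \begin{cases} 2^{-1/2}(1 - \E\zeta)\,\rho_s & \text{if } s \leq 1, \\ -M\cZ_s^{-1}\big(g_s + 2^{-1/2}\zeta_su_s\big) & \text{if } 1 < s \leq n+1. \end{cases}
\end{align*}
Thus $I_3 = \sqrt2\,\E_\Q\int_0^{n+1}\langle\hat G_s,k_s\rangle\, ds$, and \eqref{eqn:bootstrap} gives
\begin{align}\label{eqn:I3_first}
 |I_3| \leq Ca\Gamma e^{\eta n}\int_0^{n+1}\nn{k_s}_\Q\, ds.
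\end{align}
The interval $[0,1]$ contributes at most $Cm^5\omega^2$ to the integral, by \eqref{eqn:zeta_small} and \eqref{eqn:jacobian}. For the remaining times we use the Cauchy--Schwarz inequality and $\|M^2\sup_s\cZ_s^{-1}\|_{L^2} \leq C$ to obtain
\begin{align*}
 \int_1^{n+1}\big(\E_\Q\|k_s\|_j^2\big)^{1/2}ds \leq Cn^{1/2}\beta_j, \qquad \beta_j := \Big\|\Big(\int_1^{n+1}\big(\|g_s\|_j^2 + \|u_s\|_j^2\big)\, ds\Big)^{1/2}\Big\|_{L^4(\PP)}.
\end{align*}
We need two bounds on $\beta_j$. The Burkholder--Davis--Gundy inequality, \eqref{eqn:zeta_small} and \eqref{eqn:control_small} give, for all $j$,
\begin{align}\label{eqn:beta_near}
 \beta_j \leq C\|\zeta - \E\zeta\|_{L^4} + \omega \leq Cm^{5/4}\omega^{1/2}.
\end{align}

For $|j| > m$ the control vanishes on $Q_j$, and we estimate $g$ directly. Replace $\varphi^\pm$ in the definition of $\zeta$ by the solutions started at time $1$ from the constants $\pm l$. Since $\zeta_0'$ is supported in $[0,1]$, the resulting variable is a smooth function of $\one_B(\varphi^l - \varphi^{-l}) \in L^2([n,n+1] \times \Lambda)$ with gradient bounded by $Cm/\omega$. By Remark \ref{rem:ibp} and \eqref{eqn:jacobian}, its integrand satisfies
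\begin{align*}
 \|g_s\|_j \leq \frac{Cm}{\omega}\sum_{|i| \leq m}e^{Kn - |i-j|} \leq \frac{Cm^4}{\omega}\, e^{Kn + m - |j|}.
\end{align*}
These variables converge to $\zeta$ in $L^2$ as $l \to \infty$. So their integrands converge, and the bound holds for the integrand of $\zeta$. Hence
\begin{align}\label{eqn:beta_far}
 \beta_j \leq Cn^{1/2}m^4\omega^{-1}e^{Kn + m - |j|} \qquad \text{for } |j| > m.
\end{align}
We insert \eqref{eqn:beta_near} for $|j| \leq 4m$ and \eqref{eqn:beta_far} for $|j| > 4m$ into \eqref{eqn:I3_first}. Using $\sum_{|j| > 4m}e^{-(1-\eta)|j|} \leq Ce^{-2m}$, we find
\begin{align}\label{eqn:I3}
 |I_3| \leq Cn^5e^{\eta n}\big(e^{16K\eta n - cn/8} + e^{cn/4 - 3Kn}\big)\, a\,\Gamma \leq Cn^5e^{-cn/25}\, a\,\Gamma,
\end{align}
because $\eta(1 + 16K) \leq 17c/200$.

\emph{Step 6: conclusion.} Adding the bounds on $I_1$, $I_2$ and $I_3$, and taking the supremum over $x$, $h$ and $F$, we get from \eqref{eqn:I2} and \eqref{eqn:I3}
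\begin{align*}
 a \leq Ce^{(K+1)n} + C\big(e^{-n/2} + n^5e^{-cn/25}\big)\, a.
\end{align*}
Choose $n = n(\lambda,r,\bar\chi)$ so large that the factor in front of $a$ on the right is at most $1/2$. Since $a$ is finite, $a \leq 2Ce^{(K+1)n}$. This bound depends neither on $T$ nor on $L$.
\end{proof}

\begin{corollary}\label{cor:gradient}
If $\chi_L \leq \bar\chi$, every solution $\varphi^x$ satisfies \eqref{eqn:gradient} for all $s \geq 0$, with $A$ and $\eta$ depending only on $\lambda$, $r$ and $\bar\chi$.
\end{corollary}

\begin{proof}
Square \eqref{eqn:G_local} and sum over $j$. By the inequalities of Minkowski and Young,
\begin{align*}
 \Big(\sum_j|\nabla F|_{s,j}^2\Big)^{1/2} \leq \Big(\sum_{j \in \Z^3}e^{-\eta|j|}\Big)\sum_{t \geq s}e^{-\eta(t-s)}\|\nabla_tF\|. &\qedhere
\end{align*}
\end{proof}

\subsection{Transportation inequalities}

We can now state and prove our main result. Recall that $\bP_x$ is the law of $\varphi^x$ on $E = C([0,\infty),\cS)$.

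\begin{theorem}\label{thm:main}
Let $\lambda > 0$ and $r \in \R$.
\begin{itemize}
 \item[(i)] For every $\bar\chi < \infty$ there is $C = C(\lambda,r,\bar\chi) < \infty$ with the following property. If $L \in \N$ and $\chi_L \leq \bar\chi$, then for every $x \in \cS$ and every probability measure $\nu$ on $E$,
 \begin{align*}
  \inf_{\pi \in \Pi(\nu,\bP_x)}\int_{E \times E}\ \sum_{k = 0}^\infty\ \sup_{k \leq t < k+1}\|\varphi_t - \psi_t\|^2\, d\pi(\varphi,\psi) \leq C\, H(\nu\,|\,\bP_x).
 \end{align*}
 \item[(ii)] Conversely, if this inequality holds with a constant $C$ for some $L$, some $x$ and all $\nu$, then $\chi_L \leq C/2$.
\end{itemize}
In particular, it holds with a constant independent of $L$ if and only if $\sup_L\chi_L < \infty$.
\end{theorem}

\begin{proof}
Part (i) follows from Corollary \ref{cor:gradient} and Theorem \ref{thm:criterion}.

For (ii), let $F$ be bounded, measurable and $\ell$-Lipschitz for $d$. Then $T_2(C)$ gives $\int F\, d\nu - \int F\, d\bP_x \leq \ell\sqrt{CH(\nu\,|\,\bP_x)}$. Taking $d\nu$ proportional to $e^{\theta F}d\bP_x$, we obtain
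\begin{align}\label{eqn:laplace}
 \log\int e^{\theta F}\, d\bP_x \leq \theta\int F\, d\bP_x + C\theta^2\ell^2/4 \qquad \text{for all } \theta \in \R.
\end{align}
In particular the variance of $F$ is at most $C\ell^2/2$. Apply this to $\langle\varphi_t,1\rangle$ truncated at $\pm R$, for which $\ell = L^{3/2}$. Let $t \to \infty$, using Proposition \ref{prop:sync} with $\bar\chi = \chi_L$, and then let $R \to \infty$. Since $\mu_L$ is symmetric, we obtain $L^3\chi_L \leq CL^3/2$.
\end{proof}

\begin{corollary}\label{cor:limits}
Assume $\bar\chi = \sup_L\chi_L < \infty$, and let $C$ be as in Theorem \ref{thm:main}. Then $T_2(C)$ holds for the law of the stationary solution on every torus. It also holds for every measure on a path space over $\R^3$, as in Section \ref{sec:criterion}, whose projections are weak limits of those of solutions on tori of size $L \to \infty$.
\end{corollary}

\begin{proof}
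The shift by an integer time $n$ is $1$-Lipschitz for $d$, so the law of $(\varphi^x_{n+t})_{t \geq 0}$ satisfies $T_2(C)$. It converges to the stationary law by Proposition \ref{prop:sync}. Inequality \eqref{eqn:dual} is stable under weak convergence, so Lemma \ref{lemma:proj} gives the first claim. The second follows in the same way, because orthonormal test functions on $\R^3$ remain orthonormal on all large tori.
\end{proof}

The dynamics on $\R^3$ is constructed in \cite{DHYZ25} as a limit of this kind. Our second theorem is the contraction estimate \eqref{eqn:contraction_intro}. We derive it from the gradient estimate by Kuwada's duality argument \cite{Kuw10}.

\begin{theorem}\label{thm:contraction}
Assume $\chi_L \leq \bar\chi$. There are $A,\eta > 0$, depending only on $\lambda$, $r$ and $\bar\chi$, such that for all $x,y \in \cS$,
\begin{align*}
 \inf_{\pi \in \Pi(\bP_x,\bP_y)}\int_{E \times E}\ \sup_{t \geq 0}\, e^{2\eta t}\|\varphi_t - \psi_t\|^2\, d\pi(\varphi,\psi) \leq A\,\|x - y\|^2.
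\end{align*}
In particular, $\W_2(P_t(x,\cdot),P_t(y,\cdot)) \leq \sqrt A\, e^{-\eta t}\|x-y\|$ for the $L^2$ distance.
\end{theorem}

\begin{proof}
By Lemma \ref{lemma:proj} it suffices to consider a projection, with the norm $|\cdot|_{d_\eta}$. Its dual norm is $|q|_* = \sum_le^{-\eta t_l}|q_l|$. Assume first that $h = y - x$ is bounded. For a bounded Lipschitz function $f_0$ let $f_\theta(z) = \inf_{z'}\{f_0(z') + |z - z'|_{d_\eta}^2/(2\theta)\}$. Then $\partial_\theta f_\theta + \frac12|\nabla f_\theta|_*^2 \leq 0$. As in the proof of Theorem \ref{thm:criterion}, we may mollify and treat $f_\theta$ as smooth. With $b_\theta^2 = \E|\nabla f_\theta(\pr\varphi^{x+\theta h})|_*^2$, Corollary \ref{cor:gradient} at $s = 0$ gives
\begin{align*}
 \frac{d}{d\theta}\,\E f_\theta(\pr\varphi^{x+\theta h}) \leq -\frac12b_\theta^2 + \sqrt A\,\|h\|\, b_\theta \leq \frac A2\|h\|^2.
\end{align*}
Integration over $\theta \in [0,1]$ and Kantorovich duality prove the claim. For general $h \in L^2 \cap \cS$, approximate $h$ by $e^{\sigma\Delta}h$ with $\sigma \to 0$, and use the continuity of the flow and the lower semicontinuity of $\W_2$.
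\end{proof}

\section{Tail estimates for functionals}\label{sec:tails}

Theorem \ref{thm:main} yields deviation bounds which are uniform in the volume and in the length of the observation window. They require no burn-in period.

\begin{corollary}\label{cor:tails}
Assume $\chi_L \leq \bar\chi$, and let $C$ be as in Theorem \ref{thm:main}. Let $F \colon E \to \R$ be $\bP_x$-integrable and $\ell$-Lipschitz for $d$. Then
\begin{align*}
 \bP_x\Big\{F - \int F\, d\bP_x > \delta\Big\} \leq \exp\Big(-\frac{\delta^2}{C\ell^2}\Big) \qquad \text{for all } \delta > 0.
\end{align*}
\end{corollary}

\begin{proof}
Inequality \eqref{eqn:laplace} extends to $F$ by truncation and Fatou's lemma. Apply Markov's inequality with $\theta = 2\delta/(C\ell^2)$.
\end{proof}

\begin{example}
Let $k$ be a smooth kernel with $\int|k| \leq 1$, let $g \colon \R \to \R$ be bounded and $1$-Lipschitz, and let $T \in \N$. The space--time average
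\begin{align*}
 F(\varphi) = \frac1{TL^3}\int_0^T\!\!\int_\Lambda g\big((k * \varphi_t)(y)\big)\, dy\, dt
\end{align*}
is $(TL^3)^{-1/2}$-Lipschitz for $d$. In the high temperature phase it therefore deviates from its mean by more than $\delta$ with probability at most $2\exp(-\delta^2TL^3/C)$. This is the rate for an average of $TL^3$ independent variables. The constant does not depend on the initial condition or on the width of the kernel.
\end{example}

\section{Appendix}

\subsection{Local a priori bounds}

We work with \eqref{eqn:mollified} for $u = 0$ and continuous initial data. All bounds are uniform in $\varepsilon$ and $L$. Extend $W$ to negative times, enlarging the filtration accordingly. Define $X$, $Y$, $Z$ by
\begin{align*}
 (\partial_t - \Delta)X = \sqrt2\,\xi_\varepsilon, \qquad (\partial_t - \Delta)Y = X^3 - 3c^{(1)}_\varepsilon X, \qquad (\partial_t - \Delta)Z = X^{:2:} := X^2 - c^{(1)}_\varepsilon,
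\end{align*}
with $X_{-2} = 0$ and $Y_{-1} = Z_{-1} = 0$. Put $v = \varphi - X$ and $w = v + \lambda Y$.

Let $(\theta_j)$ be a smooth partition of unity formed by translates of one function supported within distance $1$ of $Q_0$, and set $\tilde\theta_j = \sum_{|i-j| \leq 3}\theta_i$. For $t \in (0,1]$ we use norms adapted to the length $\sqrt t$:
\begin{align*}
 \|f\|_{H^\alpha_t} = \|(1 - t\Delta)^{\alpha/2}f\|, \qquad \|f\|_{C^\alpha_t} = \|f(\sqrt t\,\cdot)\|_{C^\alpha}.
\end{align*}
For $\alpha < 0$ we have $\|f\|_{C^\alpha_t} \leq Ct^{\alpha/2}\|f\|_{C^\alpha}$. By scaling, the usual product rules hold uniformly in $t$: if $\alpha > \beta > 0$ and $\beta' > \beta$, then
\begin{align}\label{eqn:products}
 \|fg\|_{C^{-\beta}_t} \leq C\|f\|_{C^{-\beta}_t}\|g\|_{C^\alpha_t}, \qquad \|fg\|_{H^{-\beta'}_t} \leq C\|f\|_{C^{-\beta}_t}\|g\|_{H^\alpha_t}.
\end{align}

We quote two results.

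\begin{theorem}\label{thm:apriori}
The following random variables have moments of all orders, bounded uniformly in $j$, $\varepsilon$ and $L$.
\begin{itemize}
 \item[(i)] The suprema over $t \in [0,1]$ of
 \begin{align*}
  \|\theta_jX_t\|_{C^{-1/2-\kappa}}, \quad \|\theta_jX_tY_t\|_{C^{-1/2-\kappa}}, \quad \|\theta_jX^{:2:}_t\|_{C^{-1-\kappa}}, \quad \|\theta_jZ_t\|_{C^{1-\kappa}}, \quad \|\theta_j(|\nabla Z_t|^2 - c^{(2)}_\varepsilon)\|_{C^{-\kappa}}.
 \end{align*}
 \item[(ii)] The supremum of $t^{1/2}\|\theta_jw_t\|_{C^{1/2+2\kappa}_t}$ over $t \in (0,1]$ and over all initial conditions.
\end{itemize}
\end{theorem}

Part (i) consists of the standard stochastic estimates, cf. \cite[Section 10]{Hai14} and \cite{CC18,JP23}. Part (ii) is the space--time localization bound of Moinat and Weber \cite{MW20}; see also \cite[Appendix A]{DHYZ25}. Their setting is reached by passing to $\lambda^{1/2}\varphi$ and absorbing $r'$ into the second counterterm. They show that, near $Q_j$ and at times comparable to $t$, one has $|v| \leq C\Theta$ with $\Theta = \max(t^{-1/2},\mathcal N)$. Here $\mathcal N$ is a maximum of powers of the local norms of finitely many polynomials in the noise, and it has all moments \cite[Theorem 2.1]{MW20}. Their proof \cite[Section 4]{MW20} also bounds the H\"older seminorm of $w$ of any order $\alpha < 1$ by $C\Theta^{1+\alpha}$. Together these two bounds are (ii).

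\subsection{Proof of Proposition \ref{prop:jacobian}}

The difference of two solutions equals the difference of their remainders $w$. So \eqref{eqn:coming_down} for $t \leq 1$ follows from Theorem \ref{thm:apriori}(ii), Fatou's lemma and continuity in the initial data. For $t > 1$ we use the Markov property.

The proof of \eqref{eqn:jacobian} follows the strategy of \cite{KT22,DHYZ25}, with a short time interval taking the place of a small coupling constant. It uses the exponential transform of \cite{JP23}, the time dependent weights of \cite{HL15}, and a restart at stopping times which goes back to \cite{CLL13}. We work at fixed $\varepsilon$ until the last step. By linearity, positivity and translation invariance we may assume that $h \geq 0$ is supported in $Q_0$ and that $\|h\| \leq 1$. Parameters $\sigma,\tau \in (0,1]$ and $R \geq 1$ will be chosen below.

\emph{Step 1: a transformation.} The function $J_{t,0}h$ solves the heat equation with the potential
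\begin{align*}
 -3\lambda X^{:2:} - 6\lambda Xv - 3\lambda v^2 - 9\lambda^2c^{(2)}_\varepsilon - r'.
\end{align*}
Set $Z' = Z - e^{\sigma\Delta}Z$ and $V_t = e^{3\lambda Z'_t}J_{t,0}h$. A direct computation gives
\begin{align*}
 (\partial_t - \Delta)V = b \cdot \nabla V + (U - 3\lambda v^2)V,
\end{align*}
where $b = -6\lambda\nabla Z'$ and
\begin{align*}
 U = 9\lambda^2\big(|\nabla Z'|^2 - c^{(2)}_\varepsilon\big) - 3\lambda e^{\sigma\Delta}X^{:2:} + 6\lambda^2XY - 6\lambda Xw - r'.
\end{align*}
By the maximum principle $0 \leq V \leq \bar V$, where $\bar V$ solves the same equation without the term $-3\lambda v^2$ and $\bar V_0 = V_0$. Define the adapted nondecreasing processes
\begin{align*}
 R_j(t) &= \sup_x\sup_{0 < s \leq t}\Big(s^{\kappa/2}\|\theta_jb_s\|_{C^{-\kappa}_s} + s^{3/4+\kappa/2}\|\theta_jU_s\|_{C^{-1/2-\kappa}_s}\Big), \\
 S_j(t) &= 3\lambda\sup_{0 \leq s \leq t}\ \sup_{Q_j}|Z'_s|.
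\end{align*}
By Theorem \ref{thm:apriori} and \eqref{eqn:products}, all moments of $R_j(1)$ are bounded by constants depending on $\sigma$. Since $Z$ is H\"older continuous, $\|S_j(1)\|_{L^q} \leq C_q\sigma^{1/4}$ for every $q$. Let
\begin{align*}
 T = \tau \wedge \inf\big\{t > 0 : R_j(t) > R(1 + |j|)^\kappa \text{ or } S_j(t) > 1 + |j|/2 \text{ for some } j\big\}.
\end{align*}
A union bound with a high moment shows that $\PP(T < \tau)$ can be made arbitrarily small, uniformly in $\tau$, by choosing first $\sigma$ small and then $R$ large.

\emph{Step 2: a pathwise estimate.} We claim that there is $C_0$, independent of $\sigma$ and $R$, such that for $\tau \leq \tau_0(R)$,
\begin{align}\label{eqn:pathwise}
 \sup_{t \leq T}\|J_{t,0}h\|_j \leq C_0e^{-3|j|/2}.
\end{align}
This is clear if $T = 0$. Otherwise let
\begin{align*}
 \mathcal M = \sup_{0 < t < T}\max_j\, e^{(3-t)|j|}\|\theta_j\bar V_t\|_{H^{1+2\kappa}_t},
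\end{align*}
which is finite for fixed $\varepsilon$ and $L$. For $s < T$, \eqref{eqn:products} gives
\begin{align*}
 \|\theta_i(b_s \cdot \nabla\bar V_s + U_s\bar V_s)\|_{H^{-1/2-2\kappa}_s} \leq CR(1 + |i|)^\kappa s^{-3/4-\kappa/2}\|\tilde\theta_i\bar V_s\|_{H^{1+2\kappa}_s}.
\end{align*}
For $0 < s < t \leq 1$ we have
\begin{align*}
 \|\theta_je^{(t-s)\Delta}(\theta_if)\|_{H^{1+2\kappa}_t} \leq C\Big(\frac t{t-s}\Big)^{3/4+2\kappa}e^{-4|i-j|}\|\theta_if\|_{H^{-1/2-2\kappa}_s}.
\end{align*}
For nearby cubes this is a bound on a Fourier multiplier. For distant cubes it follows from the Gaussian decay of the heat kernel and its derivatives. In the same way, $\|\theta_je^{t\Delta}V_0\|_{H^{1+2\kappa}_t} \leq Ce^{-4|j|}$, because $S_0(0) \leq 1$. The growth of the coefficients is absorbed by the weights:
\begin{align*}
 e^{(3-t)|j|}e^{-4|i-j|}e^{-(3-s)|i|}(1 + |i|)^\kappa \leq Ce^{-|i-j|}(t-s)^{-\kappa}.
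\end{align*}
Duhamel's formula now yields
\begin{align*}
 \mathcal M \leq C + CR\,\mathcal M\sup_{t \leq \tau}\int_0^t\Big(\frac t{t-s}\Big)^{3/4+2\kappa}(t-s)^{-\kappa}s^{-3/4-\kappa/2}\, ds \leq C + CR\,\tau^{1/5}\mathcal M,
\end{align*}
with $C$ independent of $\sigma$ and $R$. If $CR\tau^{1/5} \leq 1/2$, then $\mathcal M \leq 2C$. Before time $T$ we have $J_{t,0}h \leq e^{1 + |j|/2}\bar V_t$ on $Q_j$. This proves \eqref{eqn:pathwise} for $t < T$, and by continuity for $t = T$.

\emph{Step 3: restart.} Let $c_j$ be the supremum of $\|\sup_{t \leq \tau}\|J_{t,0}h\|_j\|_{L^p}$ over all initial conditions and all $h$ as above. It is finite, since for fixed $\varepsilon$ the potential is bounded above by a constant. For $t \geq T$ we decompose $J_{t,0}h = \sum_iJ_{t,T}(\one_{Q_i}J_{T,0}h)$. The strong Markov property, translation invariance and \eqref{eqn:pathwise} give
\begin{align*}
 c_j \leq C_0e^{-3|j|/2} + \PP(T < \tau)^{1/p}\sum_ic_{j-i}\, C_0e^{-3|i|/2}.
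\end{align*}
With $\Sigma = \sum_je^{|j|}c_j$ and $C_1 = C_0\sum_{j \in \Z^3}e^{-|j|/2}$, this implies $\Sigma \leq C_1 + C_1\PP(T < \tau)^{1/p}\,\Sigma$. We choose $\sigma$ and $R$ such that $C_1\PP(T < \tau)^{1/p} \leq 1/2$, and we take $\tau = \tau_0(R)$. Then $\Sigma \leq 2C_1$. Using the Markov property at the times $\tau, 2\tau, \ldots$ in the same way, we obtain
\begin{align*}
 \sum_je^{|j|}\Big\|\sup_{t \leq n\tau}\|J_{t,0}h\|_j\Big\|_{L^p} \leq \sum_{k = 1}^n(2C_1)^k.
\end{align*}
This proves \eqref{eqn:jacobian} for the mollified equation, uniformly in $\varepsilon$ and $L$.

\emph{Step 4: the limit.} Integrating along the segment from $x$ to $x + h$ gives the same bound for $\varphi^{x+h} - \varphi^x$ when $x$ and $h$ are continuous. By Fatou's lemma it survives the limit $\varepsilon \to 0$. By continuity of the flow it extends to $x \in \cS$ and bounded $h$. Finally we replace $h$ by $\theta h$, divide by $\theta$, and let $\theta \to 0$. \qed

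\end{document}
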